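# Asymptotic Theory of Eigenvalues for Arbitrary Polynomials of Random Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Free probability predicts the spectrum of a polynomial in large independent random matrices, but the accuracy of this prediction has been known only under additional assumptions. We prove that for $n\times n$ Wigner matrices with sub-Gaussian entries, the eigenvalue distribution function of every self-adjoint polynomial is within $O((\log n)^6/n)$ of its free limit. This rate is optimal up to the logarithm. It needs no stability or regularity condition, and it holds simultaneously for all polynomials of a given degree. We also prove that the eigenvalue distribution of every polynomial in independent matrices with i.i.d. sub-Gaussian entries converges to the Brown measure. The entries may be discrete. Both results rest on a local law for block matrices whose constants do not depend on the coefficients.

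*Running title*: Eigenvalues of Random Matrix Polynomials

## 1 Introduction

Random matrices in applications are often built from simpler ones by addition and multiplication. Sample covariance matrices, transfer matrices and Jacobians of linear networks are examples. Inference in such models requires knowing where the eigenvalues lie and how far they can deviate.

For a self-adjoint polynomial in Wigner matrices, the limiting eigenvalue distribution was identified by Voiculescu (1991) and Dykema (1993). Convergence of the norm is due to Haagerup and Thorbjørnsen (2005) and Anderson (2013). See Bandeira, Boedihardjo and van Handel (2023) and Banna, Dabo and Merlevède (2026) for related comparisons with free models. For a single Wigner matrix much more is known: the eigenvalue counting function is within a power of $\log n$ of its limit (Erdős, Yau and Yin, 2012). This property is called rigidity. For general polynomials, Erdős, Krüger and Nemish (2020) proved bulk rigidity under boundedness and stability conditions on an associated matrix equation. Whether rigidity holds for every polynomial, throughout its spectrum, has remained open.

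Without self-adjointness, even the limit is difficult to establish. The expected limit is the measure of Brown (1986), and Śniady (2002) showed that it appears after a small Gaussian perturbation. Without perturbation, the known cases include the circular law (Girko, 1984; Tao and Vu, 2010), products (O'Rourke and Soshnikov, 2011), and quadratic polynomials in complex Gaussian matrices (Cook, Guionnet and Husson, 2022). Han (2026) treats arbitrary degree when the entries have a bounded density. This leaves out basic models such as random sign matrices.

One step of our proof echoes the method of Fan, Fan, Han and Lv (2022) for spiked eigenvectors. They express the target as an integral of a Green function and extract a finite-rank part by the Sherman–Morrison–Woodbury formula. What remains is a small matrix of bilinear forms, which they expand around an implicitly defined deterministic center. Their expansion requires a spike much larger than the noise. We apply a similar extraction and expansion $n$ times, with each new row and column as the finite-rank part. A change of basis makes the expansion valid inside the spectrum.

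The contribution of this paper is a solution of both problems for sub-Gaussian entries. Section 2 introduces the model, Section 3 states the results, and Section 4 gives two applications. Section 5 presents the underlying theory for block matrices, and Section 6 discusses its limits. All proofs are in the appendices.

## 2 Model setting and theoretical setup

### 2.1 Model setting

Let $W=(W_1,\dots,W_k)$ be Hermitian $n\times n$ random matrices. Let $s=(s_1,\dots,s_k)$ be free standard semicircular elements in a von Neumann algebra with faithful normal tracial state $\tau$. For a self-adjoint noncommutative polynomial $P$, write $\lambda_1\le\dots\le\lambda_n$ for the eigenvalues of $P(W)$, and put
$$F_{n,P}(x)=n^{-1}\#\{a:\lambda_a\le x\},\qquad F_P(x)=\tau\big[1_{(-\infty,x]}(P(s))\big].$$

We also consider matrices $X=(X_1,\dots,X_k)$ without symmetry, whose limit is a free circular family $c=(c_1,\dots,c_k)$. The Brown measure of $P(c)$ is the compactly supported probability measure $\mu_P$ with
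$$\int\log|\zeta-z|\,d\mu_P(\zeta)=\tau\big[\log|P(c)-z|\big],\qquad z\in\mathbb C.$$

Both models reduce to the linear pencils
$$H=I_n\otimes A_0+\sum_{j=1}^kW_j\otimes A_j,\qquad h=1\otimes A_0+\sum_{j=1}^ks_j\otimes A_j,\tag{1}$$
where $A_0,\dots,A_k$ are Hermitian $m\times m$ matrices. We view $H$ as an $n\times n$ array of $m\times m$ blocks.

### 2.2 Theoretical setup

Set $\ell=\log n$. The symbols $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ denote the operator, Frobenius and trace norms, and $s_{\min}$ is the least singular value. The trace $\operatorname{tr}$ is unnormalized, and $\operatorname{Im}T=(T-T^*)/(2i)$. An $m\times m$ matrix acts on block matrices as $I\otimes T$. For a block matrix with at most $n$ block rows, let $\varphi(T)=n^{-1}\sum_aT_{aa}$, so that $\|\varphi(T)\|_1\le\|T\|_1/n$. Let $\mathcal N(H)$ be the number of nonpositive eigenvalues of $H$, and let $\mathcal N(h)=(\tau\otimes\operatorname{tr})1_{(-\infty,0]}(h)$.

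For $Z\in\mathbb C^{m\times m}$ with $\Gamma=\operatorname{Im}Z\succ0$, define
$$G(Z)=(H-Z)^{-1},\qquad M(Z)=(\tau\otimes\mathrm{id})(h-Z)^{-1},\qquad S(T)=\sum_{j=1}^kA_jTA_j.$$
It is known that $\operatorname{Im}M\succ0$ and that $M$ solves the Dyson equation
$$M^{-1}=A_0-Z-S(M);\tag{2}$$
see Haagerup and Thorbjørnsen (2005). We often use the elementary relations
$$\operatorname{Im}G=G^*\Gamma G=G\Gamma G^*,\qquad\|\Gamma^{1/2}G\Gamma^{1/2}\|\le1.\tag{3}$$
The parameter that governs our estimates is
$$\delta(Z)=\lambda_{\min}\big(\Gamma^{1/2}(\operatorname{Im}M)\Gamma^{1/2}\big).$$
When $m=1$, $n\delta(Z)$ is roughly the number of eigenvalues within distance $\operatorname{Im}Z$ of $\operatorname{Re}Z$.

**Lemma 1.**

(a) For invertible $T\in\mathbb C^{m\times m}$, replacing $(A_j,Z)$ by $(T^*A_jT,T^*ZT)$ changes $G$ and $M$ to $T^{-1}G(T^*)^{-1}$ and $T^{-1}M(T^*)^{-1}$. The eigenvalues of $\Gamma^{1/2}(\operatorname{Im}M)\Gamma^{1/2}$ are unchanged. The choice $T=(\operatorname{Im}M)^{1/2}$ achieves $\operatorname{Im}M=I$.

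(b) Suppose $\operatorname{Im}M=I$, and put $K=S(I)$ and $R=\Gamma+K$. Then $\delta(Z)I\preceq\Gamma\preceq R\preceq I$, and $R^{1/2}M=MR^{1/2}$ is unitary. For $j\geq1$ we can write $A_j=O_jK^{1/2}$ with $\sum_jO_j^*O_j\preceq I$. Moreover,
$$\|A_jR^{-1/2}\|,\ \|A_jM\|,\ \|MA_j\|\le1,\qquad\|A_0-Z\|\le k+1,\qquad\|S(T)\|_1\le\|K^{1/2}TK^{1/2}\|_1.$$

(c) For self-adjoint $y$ and invertible $T$, both matrices over $\mathbb C$ or both matrices over the von Neumann algebra, $\mathcal N(T^*yT)=\mathcal N(y)$.

The next lemma collects two standard bounds. We use $\|\zeta\|_{\psi_1}=\sup_{p\ge1}p^{-1}(\mathbb E|\zeta|^p)^{1/p}$, so that $\mathbb P(|\zeta|>t\|\zeta\|_{\psi_1})\le2e^{-ct}$.

**Lemma 2.**

(a) Let $(\alpha_b,\beta_b)$ be independent pairs of centered complex variables with sub-Gaussian norms at most $\kappa$. Then $\sum_{b,c}Q_{bc}(\alpha_b\beta_c-\mathbb E\alpha_b\beta_c)$ has $\psi_1$ norm at most $C\kappa^2\|Q\|_F$.

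(b) If martingale differences have conditional $\psi_1$ norms bounded by constants $\sigma_a$, then their sum has $\psi_1$ norm at most $C(\sum_a\sigma_a^2)^{1/2}$.

## 3 Asymptotic distributions of eigenvalues

### 3.1 Technical conditions

**Condition 1.** The vectors $x_{ab}=\sqrt n\,((W_j)_{ab})_{j\le k}\in\mathbb C^k$, $a\le b$, are independent and centered, with $\mathbb E\exp(\|x_{ab}\|^2/\kappa^2)\le2$. For $a<b$ they satisfy $\mathbb Ex_{ab}x_{ab}^*=I_k$.

**Condition 2.** The matrices $X_1,\dots,X_k$ are independent. The entries of $\sqrt nX_j$ are i.i.d. copies of a fixed real or complex sub-Gaussian variable with mean zero and variance one.

Condition 1 covers independent real or complex Wigner matrices. Under Condition 2, the $2k$ matrices $(X_j+X_j^*)/\sqrt2$ and $(X_j-X_j^*)/(i\sqrt2)$ satisfy Condition 1. Throughout, $n$ is sufficiently large.

### 3.2 Self-adjoint polynomials

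**Theorem 1.** Assume Condition 1, and fix $d\geq1$ and $q>0$. There is $C=C(k,d,\kappa,q)$ such that, with probability at least $1-n^{-q}$,
$$\sup_{P=P^*,\ \deg P\le d}\ \sup_{x\in\mathbb R}|F_{n,P}(x)-F_P(x)|\le\frac{C(\log n)^6}{n}.$$

In terms of the quantiles $\gamma_a=\inf\{x:F_P(x)\ge a/n\}$, the theorem gives
$$\gamma_{a-r}\le\lambda_a\le\gamma_{a+r}\quad\text{for }r<a\le n-r,\qquad r=\lceil C\ell^6\rceil.$$
Edges, cusps and points where the density is unbounded are all included. If $F_P$ is continuous, the distance in Theorem 1 is at least $1/(2n)$, so only the logarithmic factor can be improved.

### 3.3 Non-self-adjoint polynomials

**Theorem 2.** Assume Condition 2, and let $P$ be any complex polynomial in $k$ noncommuting variables. Then the empirical eigenvalue distribution of $P(X_1,\dots,X_k)$ converges weakly in probability to $\mu_P$. Moreover, for each $z\ne P(0)$ there is a constant $C$ such that
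$$\mathbb P\big\{s_{\min}(P(X)-z)\le n^{-C}\big\}\le C\ell^{13}n^{-1/2}.\tag{4}$$

### 3.4 Proofs architecture

The proofs have four steps, each building on earlier ideas.

First, we linearize the polynomial, following Haagerup and Thorbjørnsen (2005) and Anderson (2013). Counting eigenvalues then amounts to computing the inertia of a pencil, which is unchanged by congruence.

Second, we choose a congruence that gives all $m$ directions about the same spectral mass near zero. This resembles operator scaling (Gurvits, 2004), which Mai and Speicher (2024) connected with determinants of matrix semicircular elements.

Third, we reveal one row at a time and apply a finite-rank expansion in the spirit of Fan et al. (2022). The spectral parameter moves so as to cancel the leading deterministic term. Row martingales are classical (Bai and Silverstein, 2010). The moving parameter is a discrete form of the method of characteristics (Huang and Landon, 2019; von Soosten and Warzel, 2019; Erdős, Henheik and Riabov, 2025). The new point is a weighted trace norm in which errors grow at the same rate for every pencil. This replaces the stability assumption.

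Fourth, for Theorem 2 we bound the least singular value by resampling one entry. We use the exchangeable pair identity of Stein's method (Chatterjee, 2007), together with a net argument in the spirit of Rudelson and Vershynin (2016) and Cook et al. (2022).

### 3.5 Comparisons with the literature

Anderson (2015) proved a local law for the anticommutator. Erdős et al. (2020) require the solution of (2) and the inverse of its stability operator to be bounded, and they verify this for certain quadratic forms and symmetrized products. Fronk, Krüger and Nemish (2024) analyze the edges of quadratic polynomials. Within their scope, the last two works allow heavier tails than we do. For arbitrary polynomials in Gaussian unitary matrices, Banna and Mai (2020) bound the Kolmogorov distance for the mean eigenvalue distribution by $n^{-c}$, with a small exponent depending on the degree. Theorem 1 attains the exponent one for all polynomials, with a constant independent of their coefficients.

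Theorem 2 removes the density assumption of Han (2026) for sub-Gaussian entries. To our knowledge, both theorems are new.

## 4 Statistical applications

### 4.1 Bands for data-dependent polynomials

Theorem 1 gives a band of width $O(\ell^6/n)$ for the spectral distribution under a pure noise hypothesis. One event works for all coefficients. The band therefore remains valid when the polynomial, of bounded degree, is selected after seeing the data.

### 4.2 Linear residual networks

A linear residual network of fixed depth has Jacobian $J=(I+X_k)\cdots(I+X_1)$. Theorem 1 applied to $J^*J$ gives rigidity of its singular values, and Theorem 2 gives the limit of its complex eigenvalues. Both statements hold for random sign weights, and also for architectures that reuse a weight matrix in several layers.

## 5 A more general asymptotic theory

Theorems 1 and 2 follow from three results about pencils.

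**Theorem 3.** Assume Condition 1, and fix $m$ and $q$. There are constants $C_0,C$, depending only on $m,k,\kappa,q$, for which the following holds with probability at least $1-n^{-q}$. For all pencils (1) and all $Z$ with $\delta(Z)\ge\delta_n:=C_0\ell^6/n$,
$$\big\|\Gamma^{1/2}[\varphi(G)-M]\Gamma^{1/2}\big\|\le\frac{C\ell^4}{n},\tag{5}$$
$$\max_a\big\|(\operatorname{Im}M)^{-1/2}(G_{aa}-M)(\operatorname{Im}M)^{-1/2}\big\|\le\frac{C\ell}{\sqrt{n\delta(Z)}}.\tag{6}$$

**Theorem 4.** In the setting of Theorem 3, with probability at least $1-n^{-q}$, every pencil (1) satisfies $|\mathcal N(H)-n\mathcal N(h)|\le C\ell^6$.

**Theorem 5.** Assume Condition 2, fix $B_1,\dots,B_k\in\mathbb C^{m\times m}$, and let $L=I+\sum_jX_j\otimes B_j$. Then $\mathbb P\{s_{\min}(L)\le n^{-2m-1}\}=O(\ell^{13}n^{-1/2})$.

Three lemmas support these theorems. Let $\Delta(T)=\exp[(\tau\otimes\operatorname{tr})\log|T|]$ be the determinant of Fuglede and Kadison (1952). It is multiplicative, it equals $|\det T|$ on constant matrices, and along differentiable paths of invertible elements it satisfies $(\log\Delta(T))'=\operatorname{Re}(\tau\otimes\operatorname{tr})(T^{-1}T')$.

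**Lemma 3.** If $\Delta(h)>0$ and $0<\delta<1/2$, then some $\Gamma\succ0$ satisfies
$$\delta I\preceq\Gamma^{1/2}\operatorname{Im}M(i\Gamma)\,\Gamma^{1/2}\preceq3\delta I.$$

Call $B_1,\dots,B_k$ *irreducible* if they are not all zero and have no common invariant subspace other than $0$ and $\mathbb C^m$. Their adjoints are then irreducible too. The Hermitization
$$H=\begin{pmatrix}0&L\\L^*&0\end{pmatrix}\tag{7}$$
is, after reordering coordinates, a pencil (1) with block size $2m$ in $2k$ matrices.

**Lemma 4.** If the $B_j$ are irreducible, then for the pencil (7) both the norm and the condition number of $\operatorname{Im}M(i\eta)$ are bounded uniformly over $0<\eta\le1$.

**Lemma 5.** Assume Condition 2, and let the $B_j$ be irreducible. There is $c>0$ such that, with probability at least $1-e^{-cn}$, every unit vector $v\in(\mathbb C^m)^n$ with $\|Lv\|\le n^{-2}$ and $\max_b\|v_b\|\le n^{-1/3}$ satisfies $\sum_bv_bv_b^*\succeq cI$.

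## 6 Discussions

Singularities of the limiting density do not obstruct eigenvalue counting, because the count is invariant under congruence and the pencil can be rebalanced at each energy. Several questions remain. The exponent $6$ is not optimized. Theorem 1 does not locate the outermost $O(\ell^6)$ eigenvalues or exclude that many eigenvalues from a gap. Theorem 2 does not cover polynomials that also involve the adjoints $X_j^*$, and we have not treated heavy-tailed entries.

## Appendix A. Proofs of main results

We write $\lesssim$ for an inequality up to a constant. For Theorems 1, 3 and 4, constants never depend on the coefficients. For Theorems 2 and 5, they may depend on the fixed coefficients and on the entry laws. Under Condition 2 we use the standard bound $\max_j\|X_j\|\le C$, which holds with probability at least $1-e^{-cn}$ (Vershynin, 2018, Theorem 4.4.5).

### A.1 Proof of Theorem 1

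Index coordinates by the $m_0$ words of length at most $d$ in the variables $x_1,\dots,x_k$. Define a pencil $U$ by
$$(Uy)_\emptyset=y_\emptyset,\qquad(Uy)_{x_jw}=y_{x_jw}-x_jy_w.\tag{8}$$
It is triangular with unit diagonal, and the first column of $U^{-1}$ is the vector $v=(w)_w$ of all words. Let $U_0$ be $U$ without its first row.

If $P=\sum_wp_ww$ is self-adjoint, then $P=v^*Qv$ with $Q=(e_\emptyset p^T+\bar pe_\emptyset^T)/2$. Consider the Hermitian pencil
$$\begin{pmatrix}Q&U_0^*\\U_0&0\end{pmatrix}$$
of size $2m_0-1$. Congruence by $\operatorname{diag}(U^{-1},I)$ turns it into
$$\begin{pmatrix}P&*&0\\ *&*&I\\0&I&0\end{pmatrix}.$$
A further triangular congruence removes the starred blocks. By Lemma 1(c),
$$\mathcal N(H)=nF_{n,P}(0)+n(m_0-1),\qquad\mathcal N(h)=F_P(0)+m_0-1.$$
Apply Theorem 4 to the pencils of all the polynomials $P-x$. ∎

### A.2 Proof of Theorem 2

Fix $z\ne P(0)$ and write $P-z=(P(0)-z)(1+Q)$, where $Q=\sum_{j,w}q_{jw}x_jw$. With $U$ as in (8), the pencil
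$$L=U+e_\emptyset\sum_{j,w}q_{jw}x_je_w^T$$
has constant term $I$. For $y\in\mathbb C^n$, the vector $v=(w(X)y)_w$ satisfies $\|v\|\ge\|y\|$ and $\|Lv\|=\|(I+Q(X))y\|$. Thus $s_{\min}(I+Q(X))\ge s_{\min}(L)$, and Theorem 5 gives (4).

With probability tending to one, all singular values of $P(X)-z$ therefore lie in $[n^{-C},C]$. Let $\nu_z$ be the distribution of $|P(c)-z|$. Apply Theorem 1 to $(P-z)^*(P-z)$ and integrate by parts. With probability tending to one,
$$u_n(z):=\frac1n\log|\det(P(X)-z)|=\int\log\max(t,n^{-C})\,d\nu_z(t)+O(\ell^7/n).$$
The integral decreases to $u(z)=\int\log|\zeta-z|\,d\mu_P(\zeta)$, which is finite almost everywhere. Hence $u_n(z)\to u(z)$ in probability for almost every $z$.

On the event $\Omega_n=\{\|P(X)\|\le C\}$, the function $u_n$ is bounded in $L^2$ on each compact set by a deterministic constant. By uniform integrability, $1_{\Omega_n}u_n\to u$ in $L^1(dz\otimes d\mathbb P)$ on compact sets. The eigenvalue distribution and $\mu_P$ are the Laplacians of $u_n/(2\pi)$ and $u/(2\pi)$. Testing against smooth compactly supported functions proves the convergence. ∎

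### A.3 Proof of Theorem 3

First fix the pencil and $Z$, with $\delta=\delta(Z)\ge\delta_n$. Both sides of (5) and (6) are invariant under the congruences of Lemma 1(a). We may therefore assume $\operatorname{Im}M=I$ and use Lemma 1(b). Implicit constants below do not depend on $C_0\ge1$.

**Step 1: a moving spectral parameter.** For $0\le a\le n$, put
$$Z_a=Z+(1-a/n)S(M),\qquad\Gamma_a=\operatorname{Im}Z_a=\Gamma+(1-a/n)K,\qquad\theta_a=\delta+1-a/n.$$
Since $K\preceq I$,
$$\theta_aK\preceq\Gamma_a,\qquad\delta I\preceq\Gamma_a\preceq R.\tag{9}$$
Let $H_a$ be the principal submatrix of $H$ on the first $a$ blocks. Define
$$G^{(a)}=(H_a-Z_a)^{-1},\qquad D_a=\varphi(G^{(a)})-(a/n)M,\qquad D_0=0.$$
We measure errors by
$$|T|_K=\|K^{1/2}TK^{1/2}\|_1,\qquad|T|_a=\|\Gamma_a^{1/2}T\Gamma_a^{1/2}\|_1.$$
Then $|T|_K\le|T|_a/\theta_a$, and $|T|_b\le|T|_a$ for $b\ge a$. Call the index $a$ *good* if $|D_a|_a\le\ell\sqrt{\delta/n}$.

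In Steps 2–5 we condition on $H_{a-1}$ and assume that $a-1$ is good. We abbreviate
$$G'=G^{(a-1)},\qquad G=(H_{a-1}-Z_a)^{-1},\qquad D'=\varphi(G)-(a/n)M,\qquad\theta=\theta_a.$$

**Step 2: moving from $Z_{a-1}$ to $Z_a$.** Goodness gives $\|D_{a-1}\|\le\ell/\sqrt{n\delta}\le1$. By (3), both $\|\Gamma_a^{1/2}G'\|_F^2$ and $\|G'\Gamma_a^{1/2}\|_F^2$ are at most $\operatorname{tr}\operatorname{Im}G'\le2mn$. The resolvent identity reads
$$G'-G=n^{-1}G'S(M)G=n^{-1}GS(M)G'.\tag{10}$$
Since $\|S(M)\|\|G\|/n\le k/(n\delta)\le1$, it follows that
$$\|\Gamma_a^{1/2}G\|_F+\|G\Gamma_a^{1/2}\|_F\lesssim\sqrt n.\tag{11}$$
Equations (10) and (11), with $|M|_a\le m$, give
$$|D'-D_{a-1}|_a\lesssim1/n.\tag{12}$$
Thus $|D'|_a\lesssim\ell\sqrt{\delta/n}$, and (9) yields
$$\|D'\|\lesssim\frac{\ell}{\sqrt{n\delta}},\qquad\|K^{1/2}D'\|+\|D'K^{1/2}\|\lesssim\frac{\ell}{\sqrt{n\theta}},\qquad\operatorname{Im}\varphi(G)\preceq(1+\ell^{-1})I.\tag{13}$$

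By Lemma 1(b), $S(M)=T_1K^{1/2}=K^{1/2}T_2$ with $\|T_1\|,\|T_2\|\le k$. Hence $\|S(M)G'S(M)\|\lesssim1/\theta$ by (3) and (9). Iterating (10) and using (11), we obtain
$$\big|n\varphi(G')-n\varphi(G)-\varphi(GS(M)G)\big|_a=\frac1n\big|\varphi(GS(M)G'S(M)G)\big|_a\lesssim\frac1{n\theta}.\tag{14}$$

**Step 3: extracting the new row and column.** The new block column is $w=\sum_jw_j\otimes A_j$, where $w_j=((W_j)_{ba})_{b<a}$. Define
$$\xi=w^*Gw-S(\varphi(G))-\sum_j(W_j)_{aa}A_j,\qquad E=S(D')+\xi,$$
and the linear maps
$$\mathcal T(T)=n\varphi(GwTw^*G),\qquad\overline{\mathcal T}(T)=\varphi(GS(T)G).$$
By Condition 1, $\xi$ and $\mathcal T-\overline{\mathcal T}$ have conditional mean zero.

Let $g$ be the last diagonal block of $G^{(a)}$. The block inversion formula and (2) give
$$g=(M^{-1}-E)^{-1},\qquad n\varphi(G^{(a)})=n\varphi(G)+g+\mathcal T(g).$$
We expand this small matrix exactly as
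$$g-M=M(E+EgE)M.\tag{15}$$
Put $\mathcal L(T)=MTM+\overline{\mathcal T}(MTM)$. The term $\overline{\mathcal T}(M)$ cancels against the leading term in (14), leaving
$$n(D_a-D_{a-1})=\mathcal L(S(D_{a-1}))+\mu_a+r_a,\tag{16}$$
where
$$\mu_a=\mathcal L(\xi)+(\mathcal T-\overline{\mathcal T})(M),$$
$$r_a=\mathcal L\big(S(D'-D_{a-1})+EgE\big)+(\mathcal T-\overline{\mathcal T})(g-M)+r_a'.$$
Here $|r_a'|_a\lesssim1/(n\theta)$ by (14), and $\mu_a$ has conditional mean zero.

**Step 4: the linear term.** For unit vectors $p,p'\in\mathbb C^m$, the Cauchy–Schwarz inequality and (3) give
$$|\varphi(G\,pp'^*G)|_a\le\frac1n\sum_{b,c}\|\Gamma_a^{1/2}G_{bc}p\|\,\|p'^*G_{cb}\Gamma_a^{1/2}\|\le\|\operatorname{Im}\varphi(G)\|.$$
Apply this to the singular value decomposition of $S(T)$. By (13) and Lemma 1(b),
$$|\overline{\mathcal T}(T)|_a\le(1+\ell^{-1})\|S(T)\|_1\le(1+\ell^{-1})|T|_K.$$
Both $|MTM|_K$ and $|MTM|_a$ are at most $\|T\|_1$, because $R^{1/2}M$ is unitary. Therefore
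$$|\mathcal L(T)|_a\le3\|T\|_1,\qquad|\mathcal L(S(T))|_K\le\Big(1+\frac{1+\ell^{-1}}{\theta}\Big)|T|_K.\tag{17}$$
The coefficient $1+\ell^{-1}$ of $1/\theta$ is what allows Step 6 to close.

**Step 5: fluctuations and remainder.** Let $\zeta$ be the least number such that $|(\mathcal T-\overline{\mathcal T})(T)|_a\le\zeta\|K^{1/2}T\|$ for all $T$. We claim the conditional bounds
$$\Big\|\,\|\xi R^{-1/2}\|+\|R^{-1/2}\xi\|+\zeta\,\Big\|_{\psi_1}\lesssim\frac1{\sqrt{n\theta}},\qquad\Big\|\,\|R^{-1/2}\xi R^{-1/2}\|\,\Big\|_{\psi_1}\lesssim\frac1{\sqrt{n\delta}}.\tag{18}$$
Since $m$ and $k$ are fixed, we may argue entrywise. By Lemma 2(a), a centered form $w_l^*Qw_j$ has $\psi_1$ norm $O(\|Q\|_F/n)$.

For the entries of $w^*GwR^{-1/2}$ we have $\|Q\|_F\le\|K^{1/2}G\|_F\lesssim\sqrt{n/\theta}$, using $\|A_jR^{-1/2}\|\le1$. The left-sided version is the same. For $R^{-1/2}w^*GwR^{-1/2}$ we have $\|Q\|_F\le\|G\|_F\lesssim\sqrt{n/\delta}$. The terms containing $(W_j)_{aa}$ contribute $O(n^{-1/2})$ and $O((n\delta)^{-1/2})$, respectively.

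For $\zeta$, write
$$wTw^*=\sum_{j,l}w_jw_l^*\otimes O_j(K^{1/2}T)A_l$$
and expand $K^{1/2}T$ in matrix units $e_\alpha e_\beta^*$. The contribution of one unit to the $(\alpha',\beta')$ entry of $\Gamma_a^{1/2}\mathcal T(T)\Gamma_a^{1/2}$ is $\sum_{j,l}w_l^*Q_lQ_j'w_j$, where
$$Q_l=(I\otimes e_\beta^*A_l)G(I\otimes\Gamma_a^{1/2}e_{\beta'}),\qquad Q_j'=(I\otimes e_{\alpha'}^*\Gamma_a^{1/2})G(I\otimes O_je_\alpha).$$
By (3), (9) and (11), $\|Q_l\|\le\theta^{-1/2}$ and $\|Q'_j\|_F\lesssim\sqrt n$. This proves (18).

Since $\|\xi\|\le\|\xi R^{-1/2}\|$ and $\|K^{1/2}M\|\le1$, we deduce the conditional bound
$$\big\|\,|\mu_a|_a\,\big\|_{\psi_1}\lesssim(n\theta_a)^{-1/2}.\tag{19}$$

Fix any $q'>0$. Outside an event of conditional probability $n^{-q'}$, the variables in (18) are at most $C\ell$ times the stated bounds. With (13), this gives
$$\|ER^{-1/2}\|+\|R^{-1/2}E\|+\zeta\lesssim\frac{\ell}{\sqrt{n\theta}},\qquad\|R^{-1/2}ER^{-1/2}\|\le\frac{C\ell}{\sqrt{n\delta}}\le\frac12.$$
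As $\operatorname{Im}M^{-1}=-R$, it follows that $\|R^{1/2}gR^{1/2}\|\le2$. Using (15), we get
$$\|EgE\|\lesssim\frac{\ell^2}{n\theta},\qquad\|K^{1/2}(g-M)\|\lesssim\frac{\ell}{\sqrt{n\theta}},\qquad\|g-M\|\lesssim\frac{\ell}{\sqrt{n\delta}}.\tag{20}$$
Also $\|S(D'-D_{a-1})\|_1\lesssim1/(n\theta)$ by (12). Hence
$$|r_a|_a\lesssim\ell^2/(n\theta_a).\tag{21}$$

**Step 6: summation.** Set $\mu_a=0$ when $a-1$ is not good, so that the $\mu_a$ are martingale differences. Since $n\delta\ge1$,
$$\frac1n\sum_{a\le b}\theta_a^{-1}\lesssim\ell,\qquad\frac1n\sum_{a\le b}\theta_a^{-p}\lesssim\theta_b^{1-p}\quad(p=2,3).$$
By (19) and Lemma 2(b), with probability $1-O(n^{1-q'})$ we have, for every $b$,
$$\Big|\sum_{a\le b}\mu_a\Big|_K\lesssim\frac{\ell}{\theta_b},\qquad\Big|\sum_{a\le b}\mu_a\Big|_b\lesssim\ell^{3/2}.$$
Work on this event and outside the exceptional events of Step 5.

Suppose $0,\dots,b-1$ are good. By (16), (17) and (21), for all $b'\le b$,
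$$|D_{b'}|_K\le\frac{C\ell^2}{n\theta_{b'}}+\sum_{a\le b'}c_a|D_{a-1}|_K,\qquad c_a=\frac1n\Big(1+\frac{1+\ell^{-1}}{\theta_a}\Big).$$
We have $\sum_ac_a\lesssim\ell$. Comparing the sum with an integral and using $\theta_a/\theta_{b'}\le2n$, we also have
$$\prod_{a<a'\le b'}(1+c_{a'})\lesssim(\theta_a/\theta_{b'})^{1+1/\ell}\lesssim\theta_a/\theta_{b'}.$$
The discrete Gronwall inequality gives
$$|D_{b'}|_K\lesssim\frac{\ell^2}{n\theta_{b'}}+\sum_{a\le b'}c_a\frac{\ell^2}{n\theta_a}\frac{\theta_a}{\theta_{b'}}\lesssim\frac{\ell^3}{n\theta_{b'}}.$$
Summing (16) again, now in the norm $|\cdot|_b$, yields
$$n|D_b|_b\lesssim\sum_{a\le b}|D_{a-1}|_K+\ell^{3/2}+\sum_{a\le b}\frac{\ell^2}{n\theta_a}\lesssim\ell^4.$$
Since $\ell\sqrt{\delta/n}\ge\sqrt{C_0}\,\ell^4/n$, the index $b$ is good if $C_0$ is large enough. By induction all indices are good.

The case $b=n$ is (5). The last bound in (20) is (6) for the $n$th diagonal block. Condition 1 is invariant under relabeling, so a union bound gives (6) for every block.

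**Step 7: uniformity.** It suffices to consider normalized tuples $(A_0-\operatorname{Re}Z,A_1,\dots,A_k,\Gamma,M)$ with $\Gamma\succeq\delta_nI$. By Lemma 1(b), they form a subset of a ball of radius $O(n)$ in a space of fixed dimension. Choose an $n^{-10}$-net inside this subset. It has $n^{O(1)}$ points, and a union bound with large $q'$ gives (5) and (6) on the net.

Condition 1 implies $\max_j\|W_j\|\le n$ outside an event of exponentially small probability. The Green functions of a tuple and of its nearest net point then differ by $O(n^{-7})$, since both have norm at most $\delta_n^{-1}\le n$. The changes in $M$, $\Gamma^{1/2}$ and $\lambda_{\min}(\Gamma)$ are $O(n^{-9})$. The estimates therefore extend to all tuples. ∎

### A.4 Proof of Theorem 4

Work on the event of Theorem 3, with $q+1$ in place of $q$, and assume $\max_j\|W_j\|\le n$.

Suppose first that $\Delta(h)>0$, and take $Z=i\Gamma$ from Lemma 3 with $\delta=\delta_n$. Normalize so that $\operatorname{Im}M=I$. By Lemma 1(b), the coefficients now have norm at most $k+1$, and $\Gamma\succeq\delta_nI$. Apply a second congruence by $\Gamma^{-1/2}$. Neither congruence changes the counts, so we may assume
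$$\max_{0\le j\le k}\|A_j\|\le n,\qquad\delta_nI\preceq\operatorname{Im}M(i)\preceq3\delta_nI.$$
The matrix $t\operatorname{Im}M(it)=(\tau\otimes\mathrm{id})[t^2/(t^2+h^2)]$ increases with $t$. Thus (5) applies at every $Z=it$ with $t\ge1$, and
$$|\operatorname{tr}G(it)-n\operatorname{tr}M(it)|\lesssim\ell^4/t.\tag{22}$$

Define
$$f(x)=\frac2\pi\int_x^\infty\frac{dy}{(1+y^2)^2}=\frac12-\frac1\pi\operatorname{Re}\frac1{x-i}-\frac1\pi\int_1^\infty\operatorname{Re}\frac1{x-it}\,dt.$$
The first expression shows that $|f(x)-1_{\{x\le0\}}|\le(1+x^2)^{-1}$. Consequently
$$|\mathcal N(H)-\operatorname{tr}f(H)|\le\operatorname{Im}\operatorname{tr}G(i)\lesssim\ell^6,\qquad n|\mathcal N(h)-(\tau\otimes\operatorname{tr})f(h)|\lesssim\ell^6.$$
Use the second expression to compare the two traces of $f$. By (22), the boundary term and the range $t\le n^3$ contribute $O(\ell^5)$. Since $\|H\|,\|h\|\lesssim n^2$, the integrands are $O(n^3/t^2)$, so the range $t>n^3$ contributes $O(1)$. This proves the claim when $\Delta(h)>0$.

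For general $h$, Fubini's theorem gives $\Delta(h-\varepsilon)>0$ for almost every real $\varepsilon$. Apply the bound to $H-\varepsilon$ along such a sequence $\varepsilon\downarrow0$. Both counting functions are right-continuous, and the event and the constant do not depend on $\varepsilon$. ∎

### A.5 Proof of Theorem 5

A fixed similarity makes the $B_j$ simultaneously block triangular, with each diagonal family irreducible or zero. Suppose $\max_j\|X_j\|\le C$ and every diagonal block of $L$ has least singular value greater than $n^{-2}$. Then back substitution gives $\|L^{-1}\|\lesssim n^{2m}$. A zero family gives an identity block. It therefore suffices to prove, for irreducible $B_j$, that
$$\mathbb P\{s_{\min}(L)\le\varepsilon\}\lesssim\ell^{13}n^{-1/2},\qquad\varepsilon=n^{-2}.$$

**Step 1: consequences of the local law.** Let $H$ be the Hermitization (7). The function $t\mapsto\delta(it)$ is continuous and nondecreasing. It is positive at $t=1$, and by Lemma 4 it is $O(t)$. Choose $\eta\in[c\delta_n,1]$ with $\delta(i\eta)=\delta_n$. Lemma 4 gives $\eta\operatorname{Im}M(i\eta)\preceq C\delta_nI$, and (6) gives
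$$\operatorname{Im}G_{aa}(it)\preceq2\operatorname{Im}M(it)\preceq CI\qquad(\eta\le t\le1).$$
Now use the scalar inequalities
$$1_{\{|x|\le\eta\}}\le\frac{2\eta^2}{x^2+\eta^2},\qquad\frac1{\eta+|x|}\le\int_\eta^\infty\frac{dt}{x^2+t^2}.$$
They show that, for every $a$,
$$\big\|[1_{[-\eta,\eta]}(H)]_{aa}\big\|\lesssim\delta_n,\qquad\big\|[(\eta+|H|)^{-1}]_{aa}\big\|\lesssim\ell.\tag{23}$$

Let $\Omega$ be the event on which (23) holds, $\max_j\|X_j\|\le C$, and the conclusion of Lemma 5 holds for both $L$ and $L^*$. We can arrange $\mathbb P(\Omega^c)\le n^{-10}$.

On $\mathcal A=\Omega\cap\{s_{\min}(L)\le\varepsilon\}$, let $u,v$ be unit left and right singular vectors for $s_{\min}(L)$. By (23), $\|u_a\|^2,\|v_a\|^2\lesssim\delta_n$. Lemma 5 then gives
$$\sum_{j,a,b}|u_a^*B_jv_b|^2=\sum_j\operatorname{tr}\Big[\Big(\sum_au_au_a^*\Big)B_j\Big(\sum_bv_bv_b^*\Big)B_j^*\Big]\gtrsim1.$$
Each $|u_a^*B_jv_b|$ is $O(\delta_n)$, so
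$$\sum_{j,a,b}|u_a^*B_jv_b|\gtrsim\delta_n^{-1}.\tag{24}$$

**Step 2: an exchangeable pair.** Choose one of the $kn^2$ entries uniformly and replace it by an independent copy. This produces $L'$, $H'$ and the corresponding event $\Omega'$. Put $J=H'-H$. The pair $(H,H')$ is exchangeable, and
$$\mathbb E[J\mid X]=-\frac{H-I\otimes A_0}{kn^2},\qquad\mathbb E\|J\|_1^2\lesssim\frac1n.$$
Let
$$\sigma(x)=\operatorname{sign}(x)1_{\{|x|>\varepsilon\}},\qquad\chi(x)=\max\{-1,\min(x/\eta,1)\},\qquad f=\sigma-\chi.$$
Then $|f|\le1$, and $f$ vanishes outside $[-\eta,\eta]$. Set $\Xi=\operatorname{tr}[(f(H')-f(H))J]$. Exchangeability gives
$$\mathbb E\Xi=-2\,\mathbb E\operatorname{tr}[f(H)J]=\frac2{kn^2}\mathbb E\operatorname{tr}[f(H)(H-I\otimes A_0)]\lesssim\frac{\ell^6}{n^2},\tag{25}$$
because $f(H)$ has rank $O(n\delta_n)$ on $\Omega$. Here and below, the complements of $\Omega$ and $\Omega'$ contribute $O(n^{-5})$ by the Cauchy–Schwarz inequality.

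**Step 3: a lower bound for $\Xi$.** In orthonormal eigenbases $(\lambda_\beta,y_\beta)$ of $H$ and $(\lambda'_\alpha,y'_\alpha)$ of $H'$,
$$\Xi=\sum_{\alpha,\beta}[f(\lambda_\alpha')-f(\lambda_\beta)](\lambda_\alpha'-\lambda_\beta)\,|\langle y_\alpha',y_\beta\rangle|^2.$$
Restrict the sum to pairs with $\min(|\lambda'_\alpha|,|\lambda_\beta|)\le\eta$, since the other terms vanish. Then split $f=\sigma-\chi$.

All terms from $\sigma$ are nonnegative. For $|y|\le\varepsilon$ we have $[\sigma(x)-\sigma(y)](x-y)\ge|x|-\varepsilon$. On $\mathcal A$, include the two vectors $(u,\pm v)/\sqrt2$ in the eigenbasis of $H$, and let $\Pi$ project onto their span. Their terms sum to at least
$$\operatorname{tr}(\Pi|H'|)-2\varepsilon\ge2|u^*L'v|-2\varepsilon\ge2|u^*(L'-L)v|-4\varepsilon.$$

For $|y|\le\eta$ we have $[\chi(x)-\chi(y)](x-y)\le4(x-y)^2/(\eta+|x|)$. Also $(\lambda_\alpha'-\lambda_\beta)\langle y'_\alpha,y_\beta\rangle=\langle y'_\alpha,Jy_\beta\rangle$. The terms from $\chi$ therefore sum to at most
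$$4\operatorname{tr}\big[1_{[-\eta,\eta]}(H)\,J(\eta+|H'|)^{-1}J\big]$$
plus the same expression with $H$ and $H'$ exchanged. The matrix $J$ is supported on at most two block indices. By (23), the total is $O(\ell\delta_n\|J\|^2)$ on $\Omega\cap\Omega'$.

Combining these bounds with (25) gives
$$\mathbb E\big[1_{\mathcal A}|u^*(L'-L)v|\big]\lesssim\ell^7/n^2.$$
For independent copies $x',x''$ of a standardized entry and any $t\in\mathbb C$, we have $\mathbb E|x'-t|\ge\frac12\mathbb E|x'-x''|>0$. Thus (24) implies that on $\mathcal A$,
$$\mathbb E\big[|u^*(L'-L)v|\,\big|\,X\big]\gtrsim n^{-5/2}\delta_n^{-1}\gtrsim n^{-3/2}\ell^{-6}.$$
It follows that $\mathbb P(\mathcal A)\lesssim\ell^{13}n^{-1/2}$. ∎

## Appendix B. Proofs of technical lemmas

### B.1 Proof of Lemma 1

Part (a) follows by substitution, since $\Gamma\operatorname{Im}M$ changes by a similarity.

For (b), equation (2) gives $\operatorname{Im}M^{-1}=-R$. Since $M=\operatorname{Re}M+iI$, we obtain
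$$R=[I+(\operatorname{Re}M)^2]^{-1}=(M^*M)^{-1}.$$
Thus $R\preceq I$, $R$ commutes with $M$, and $R^{1/2}M$ is unitary. Take $O_j=A_jK^{-1/2}$, with the inverse taken on the range of $K$. The bounds on $A_jR^{-1/2}$, $A_jM$ and $MA_j$ follow from $A_j^2\preceq R$. The bound on $A_0-Z$ follows from (2). Finally, $T\mapsto\sum_jO_jTO_j^*$ contracts the trace norm, because $\sum_j\|O_jp\|\|O_jp'\|\le1$ for unit vectors $p,p'$.

For matrices over $\mathbb C$, part (c) is Sylvester's law of inertia. In the von Neumann algebra, let $e=1_{(-\infty,0]}(T^*yT)$. The range projection $e'$ of $Te$ has the same trace as $e$. The quadratic form of $y$ is nonpositive on its range, so $e'\wedge1_{(0,\infty)}(y)=0$. The traces of these two projections therefore sum to at most the trace of the identity. This gives $\mathcal N(T^*yT)\le\mathcal N(y)$, and using $T^{-1}$ gives the reverse inequality. ∎

### B.2 Proof of Lemma 2

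For (b), put $\sigma^2=\sum_a\sigma_a^2$. The real and imaginary parts of the $a$th difference have conditional moment generating functions at most $\exp(Ct^2\sigma_a^2)$ for $|t|\le c/\sigma_a$. Multiply these bounds at $t=\pm c/\sigma$.

In (a), the diagonal terms are covered by (b). The off-diagonal sum is four times the average of $\sum_{b\in\mathcal I,c\notin\mathcal I}Q_{bc}\alpha_b\beta_c$ over all index subsets $\mathcal I$. For fixed $\mathcal I$ the two families are independent. Apply the sub-Gaussian moment bound first in $\alpha$, and then in $\beta$ using Minkowski's inequality. For $p\ge2$ the $L^p$ norm is at most
$$C\kappa\sqrt p\,\Big(\sum_{b\in\mathcal I}\Big\|\sum_{c\notin\mathcal I}Q_{bc}\beta_c\Big\|_{L^p}^2\Big)^{1/2}\le C\kappa^2p\|Q\|_F.\qquad∎$$

### B.3 Proof of Lemma 3

On positive definite matrices, consider
$$\Phi(\Gamma)=\log\Delta(h-i\Gamma)-2\delta\log\det\Gamma+\delta\log\operatorname{tr}(\Gamma+\Gamma^{-1}).$$
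Put $\hat h=\Gamma^{-1/2}h\Gamma^{-1/2}$. Multiplicativity and the inequality $|x-i|\ge|x|^{1-2\delta}$ give
$$\log\Delta(h-i\Gamma)\ge\log\det\Gamma+(1-2\delta)\log\Delta(\hat h)=2\delta\log\det\Gamma+(1-2\delta)\log\Delta(h).$$
Hence $\Phi$ has compact sublevel sets and attains its minimum. The gradient of its first term is $\operatorname{Im}M(i\Gamma)$. At a minimizer,
$$\Gamma^{1/2}\operatorname{Im}M(i\Gamma)\,\Gamma^{1/2}=2\delta I-\delta\,\frac{\Gamma-\Gamma^{-1}}{\operatorname{tr}(\Gamma+\Gamma^{-1})}.$$
The last fraction has norm at most one. ∎

### B.4 Proof of Lemma 4

Since $h^2$ is block diagonal, the diagonal blocks of $M(i\eta)$ are $iV_1$ and $iV_2$, where $\operatorname{Im}M=\operatorname{diag}(V_1,V_2)$. Traciality gives $\operatorname{tr}V_1=\operatorname{tr}V_2$. Equation (2) becomes
$$M^{-1}=\begin{pmatrix}-iR_1&I\\I&-iR_2\end{pmatrix},\qquad R_1=\eta+\sum_jB_jV_2B_j^*,\qquad R_2=\eta+\sum_jB_j^*V_1B_j.$$
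Thus $V_1=(R_1+R_2^{-1})^{-1}$ and $V_2=(R_2+R_1^{-1})^{-1}$. In particular,
$$\operatorname{tr}(V_1R_1),\ \operatorname{tr}(V_2R_2)\le m,\qquad V_2\preceq R_1,\qquad\frac{\det R_1}{\det V_2}=\det(I+R_1R_2)=|\det M^{-1}|.\tag{26}$$

We next use the identity
$$\log|\det M^{-1}|+\tfrac12\operatorname{Re}\operatorname{tr}[MS(M)]=\log\Delta(h-i\eta).$$
To verify it, note that by (2) both sides have derivative $\operatorname{tr}\operatorname{Im}M$ in $\eta$, and both equal $2m\log\eta+o(1)$ as $\eta\to\infty$. By (26), $\operatorname{tr}[MS(M)]\ge-2m$. Hence $\det R_1\lesssim\det V_2$ for $\eta\le1$.

Order eigenvalues decreasingly. If $\Pi$ is an orthogonal projection of rank $1\le r<m$, irreducibility shows that $\Pi+\sum_jB_j\Pi B_j^*$ has rank at least $r+1$. By compactness, its $(r+1)$st eigenvalue is at least some $c>0$, uniformly in $\Pi$. Since $2R_1\succeq V_2+\sum_jB_jV_2B_j^*$, we get $\lambda_{r+1}(R_1)\gtrsim\lambda_r(V_2)$. Also $\lambda_1(R_1)\ge\lambda_1(V_2)$. Multiplying these inequalities gives
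$$\det R_1\gtrsim\frac{\lambda_1(V_2)}{\lambda_m(V_2)}\det V_2.$$
So $V_2$ has bounded condition number. The same argument with the adjoints applies to $V_1$. Both matrices are therefore comparable to $\rho I$, where $\rho$ is their common trace. Finally, $m\ge\operatorname{tr}(V_1R_1)\gtrsim\rho^2$. ∎

### B.5 Proof of Lemma 5

Work on the event $\|L\|\le C_1$. Identify $\mathbb C^m$ with $\mathbb R^{2m}$, and let $Q(v)=\sum_bv_bv_b^T$ be the real Gram matrix. The complex Gram matrix $\sum_bv_bv_b^*$ is a linear function of $Q(v)$. It is singular exactly when the range of $Q(v)$ lies in a proper complex subspace.

Let $\mathcal K$ be the compact set of positive semidefinite, trace-one real matrices with this range property. By compactness, it suffices to show that each $Q_0\in\mathcal K$ has a neighborhood that is avoided by $Q(v)$, for all $v$ as in the lemma, except with exponentially small probability.

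Let $\mathcal V$ be the range of $Q_0$, of real dimension $r$. Let $\mathbb F_j\subseteq\mathbb C$ be the real span of the support of the entries of $X_j$. Let $\mathcal W$ be the real span of the sets $\mathbb F_jB_j\mathcal V$. If $\mathcal W\subseteq\mathcal V$, then the complex span of $\mathcal V$ is a nontrivial invariant subspace, which is impossible. Thus either $\mathcal V\not\subseteq\mathcal W$ or $\dim_{\mathbb R}\mathcal W\ge r+1$.

Fix a small $t>0$, and suppose $\|Q(v)-Q_0\|_1\le t^2$. Project each $v_b$ orthogonally onto $\mathcal V$ to obtain $v'$. Then $\|v-v'\|\le t$ and $\|Lv'\|\le2C_1t$. Moreover, $v'$ belongs to the deterministic set
$$\mathcal S=\big\{y\in\mathcal V^n:\ \|y\|\le1,\ \max_b\|y_b\|\le n^{-1/3},\ \|Q(y)-Q_0\|_1\le t^2\big\}.$$
For $y\in\mathcal S$, every block of $(L-I)y$ lies in $\mathcal W$. Constants below do not depend on $t$.

*Case 1: $\mathcal V\not\subseteq\mathcal W$.* Let $\Pi$ be the real orthogonal projection onto $\mathcal W^\perp$. Then $\operatorname{tr}(\Pi Q_0)>0$ and
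$$\|Lv'\|^2\ge\operatorname{tr}(\Pi Q(v'))\ge\operatorname{tr}(\Pi Q_0)-t^2.$$
For small $t$ this contradicts $\|Lv'\|\le2C_1t$.

*Case 2: $\dim_{\mathbb R}\mathcal W\ge r+1$.* Choose a $t$-net inside $\mathcal S$ with at most $(3/t)^{rn}$ points. For a fixed net point $y$, the vectors $\sqrt n(Ly)_a$ are independent over $a$. Each is a deterministic shift of the centered sum
$$\sum_{j,b}\sqrt n(X_j)_{ab}B_jy_b.$$
Because $Q(y)$ is bounded below on $\mathcal V$, the real covariance of this sum is bounded below on $\mathcal W$. The third absolute moments of its terms add up to $O(n^{-1/3})$. Lindeberg replacement by Gaussian terms therefore gives, for large $n$,
$$\mathbb E\exp\big(-n\|(Ly)_a\|^2/t^2\big)\le Ct^{r+1}+O(t^{-3}n^{-1/3})\le2Ct^{r+1}.$$
By independence and Markov's inequality,
$$\mathbb P\{\|Ly\|\le3C_1t\}\le e^{9C_1^2n}(2Ct^{r+1})^n.$$
The union bound over the net is at most $(C't)^n$, which is exponentially small for small $t$. Outside this event no such $v'$ exists. ∎

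## References

Anderson, G. W. (2013). Convergence of the largest singular value of a polynomial in independent Wigner matrices. *Ann. Probab.* 41.

Anderson, G. W. (2015). A local limit law for the empirical spectral distribution of the anticommutator of independent Wigner matrices. *Ann. Inst. H. Poincaré Probab. Statist.* 51.

Bai, Z. and Silverstein, J. W. (2010). *Spectral Analysis of Large Dimensional Random Matrices*. Springer.

Bandeira, A. S., Boedihardjo, M. T. and van Handel, R. (2023). Matrix concentration inequalities and free probability. *Invent. Math.* 234.

Banna, M., Dabo, I.-M. and Merlevède, F. (2026). Spectral universality for matrices with non-linear correlated entries. arXiv:2609.39793.

Banna, M. and Mai, T. (2020). Hölder continuity of cumulative distribution functions for noncommutative polynomials under finite free Fisher information. *J. Funct. Anal.* 279.

Brown, L. G. (1986). Lidskii's theorem in the type II case. In *Geometric Methods in Operator Algebras*. Longman.

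Chatterjee, S. (2007). Stein's method for concentration inequalities. *Probab. Theory Related Fields* 138.

Cook, N., Guionnet, A. and Husson, J. (2022). Spectrum and pseudospectrum for quadratic polynomials in Ginibre matrices. *Ann. Inst. H. Poincaré Probab. Statist.* 58.

Erdős, L., Henheik, J. and Riabov, V. (2025). Cusp universality for correlated random matrices. *Comm. Math. Phys.*

Erdős, L., Krüger, T. and Nemish, Y. (2020). Local laws for polynomials of Wigner matrices. *J. Funct. Anal.* 278.

Erdős, L., Yau, H.-T. and Yin, J. (2012). Rigidity of eigenvalues of generalized Wigner matrices. *Adv. Math.* 229.

Fan, J., Fan, Y., Han, X. and Lv, J. (2022). Asymptotic theory of eigenvectors for random matrices with diverging spikes. *J. Amer. Statist. Assoc.* 117. arXiv:1902.06846.

Fronk, J., Krüger, T. and Nemish, Y. (2024). Norm convergence rate for multivariate quadratic polynomials of Wigner matrices. *J. Funct. Anal.*

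Fuglede, B. and Kadison, R. V. (1952).  Determinant theory in finite factors. *Ann. of Math.* 55.

Dykema, K. (1993). On certain free product factors via an extended matrix model. *J. Funct. Anal.* 112.

Girko, V. L. (1984). The circular law. *Theory Probab. Appl.* 29.

Gurvits, L. (2004). Classical complexity and quantum entanglement. *J. Comput. System Sci.* 69.

Haagerup, U. and Thorbjørnsen, S. (2005). A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group. *Ann. of Math.* 162.

Han, Y. (2026). Brown measure convergence for the spectrum of polynomials in Ginibre matrices. Preprint.

Huang, J. and Landon, B. (2019). Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials. *Probab. Theory Related Fields* 175.

Mai, T. and Speicher, R. (2024). Fuglede–Kadison determinants of matrix-valued semicircular elements. Preprint.

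O'Rourke, S. and Soshnikov, A. (2011). Products of independent non-Hermitian random matrices. *Electron. J. Probab.* 16.

Rudelson, M. and Vershynin, R. (2016). No-gaps delocalization for general random matrices. *Geom. Funct. Anal.* 26.

Śniady, P. (2002). Random regularization of Brown spectral measure. *J. Funct. Anal.* 193.

Tao, T. and Vu, V. (2010). Random matrices: universality of ESDs and the circular law. *Ann. Probab.* 38.

Vershynin, R. (2018). *High-Dimensional Probability*. Cambridge University Press.

Voiculescu, D. (1991). Limit laws for random matrices and free products. *Invent. Math.* 104.

von Soosten, P. and Warzel, S. (2019). Random characteristics for Wigner matrices. *Electron. Commun. Probab.* 24.
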